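\documentclass[10pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\SH}{\mathcal{SH}}
\newcommand{\bS}{\mathbb S}
\newcommand{\bL}{\mathbb L}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\holim}{holim}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[subsubsection]{Definition}
\newtheorem{const}[subsubsection]{Construction}
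\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}

\title{Periodic localizations and completions in motivic homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a non-empty Noetherian scheme of finite Krull dimension, and let $E$ be a $p$-local Landweber exact motivic ring spectrum of height $n\geq 1$. We prove that the $E$-localization $L_nX$ of every spectrum $X$ in $\SH(S)$ is its $E$-nilpotent completion. We then settle the motivic forms of the smashing conjecture, of chromatic convergence and, for $n\geq2$, of the telescope conjecture. The functor $L_n$ is smashing if and only if $p>n+1$; at every prime it is smashing up to completion at an explicit finite spectrum. The tower $\{L_nX\}$ converges to the $\eta$-completion of $X$ for every compact $X$. The telescope conjecture, corrected by the same finite spectrum, holds at a height $n\geq 2$ exactly when $p$ is nilpotent on $S$.
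\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsubsection*{Motivation}
Much of what is known about the stable homotopy groups of spheres is organized by height. Fix a prime $p$ and write $L_n$ for the Bousfield localization \cite{Bou} at the Johnson--Wilson spectrum $E(n)$. Two theorems of Hopkins and Ravenel \cite{Rav} make these functors usable. The \emph{smash product theorem} says that
\[L_nX\simeq L_n\bS\wedge X,\]
and its proof identifies $L_nX$ with the target of the $E(n)$-based Adams--Novikov spectral sequence. The \emph{chromatic convergence theorem} recovers a finite $p$-local spectrum from its localizations:
\[X\simeq\holim_nL_nX.\]
A third statement, Ravenel's \emph{telescope conjecture}, predicted that the kernel of $L_n$ is generated by finite spectra. Burklund, Hahn, Levy and Schlank disproved it for all $n\geq2$ \cite{BHLS}.

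\medskip

The same questions arise in the Morel--Voevodsky category $\SH(S)$. For connective theories the relation between localization and completion is well understood. Over a perfect field, Mantovani \cite{Man} showed for a large class of connective ring spectra $E$ that the localization $X_E$ of a connective spectrum is its nilpotent completion $X^\wedge_E$. For algebraic cobordism $MGL$ both are the completion at the Hopf map $\eta$. Bachmann and \O stv\ae r \cite{BO} extended the description of $X^\wedge_E$ to general bases. These arguments go through the Postnikov tower, so they do not apply to periodic theories such as algebraic K-theory.

Periodic motivic theories and their localizations were studied by Hornbostel \cite{Hor}, Naumann--Spitzweck--\O stv\ae r \cite{NSO} and Joachimi \cite{Joa}. Culver and Quigley \cite[Section 6]{CQ} proposed motivic smashing and telescope conjectures, and Balderrama, Ormsby and Quigley \cite{BOQ} described localization at $KGL/2$. The topological proofs meet two obstacles. They use the nilpotence theorem, which fails because $\eta$ is not nilpotent. They also use that finite spectra are built from spheres, which fails for most smooth schemes.

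\subsubsection*{Main Content}
Let $S$ be a non-empty Noetherian scheme of finite Krull dimension, and work $p$-locally. Let $E$ be a Landweber ring of height $n\geq1$ in the sense of \ref{def:landweber}, for instance $v_n^{-1}MGL$, or $KGL$ when $n=1$. Localization at $E$ depends only on $n$, and we denote it by $L_n$. In \ref{const:F} we define a finite spectrum $F$, depending on $p$ and $n$, as a summand of a smash power of a projective space. It is the sphere if $p>n+1$, and a suspension of the cone of $\eta$ if $(p,n)=(2,1)$. Our first result needs no connectivity or cellularity hypothesis on $X$.

\begin{thm}[\ref{thm:smash} and \ref{thm:converse}]\label{thm:1}
For every $X\in\SH(S)$ there are natural isomorphisms
\[X^\wedge_E\simeq L_nX\simeq(L_n\bS\wedge X)_F.\]
The functor $L_n$ is smashing if and only if $p>n+1$.
\end{thm}

In particular the smashing conjecture is false at $p=2$, at every positive height and over every base. The construction of $F$, and its use to produce a horizontal vanishing line, come from the work of Smith and Hopkins--Ravenel \cite[Chapter 8 and Appendix C]{Rav}. In topology one then removes $F$ by the thick subcategory theorem. Motivically it cannot be removed, and \ref{thm:converse} determines which spectra with free even cobordism can replace it.

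The second result compares the periodic localizations with the connective one of \cite{Man}.

\begin{thm}[\ref{thm:convergence}]\label{thm:2}
For every compact $X\in\SH(S)$ there is a natural isomorphism $X^\wedge_\eta\simeq\holim_nL_nX$.
\end{thm}

This applies to the suspension spectrum of any smooth $S$-scheme of finite type. The main step is \ref{prop:flat}: in each Chow degree, the cobordism of a compact spectrum has finite flat dimension over the Lazard ring. These modules are in general not finitely generated. We control them by descending to a spherical polynomial ring in finitely many variables.

Finally, let $\cA_n(S)$ be the localizing subcategory generated by the compact $E$-acyclic spectra. We say that the \emph{telescope conjecture} holds over $S$ at height $n$ if $F\wedge X\in\cA_n(S)$ for every $E$-acyclic $X$. For $p>n+1$ this says that $L_n$ is a finite localization. For $p\leq n+1$ the statement without $F$ is always false, because $L_n$ does not preserve sums.

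\begin{thm}[\ref{thm:teltrue} and \ref{thm:telfalse}]\label{thm:3}\leavevmode
\begin{enumerate}
\item If $p$ is nilpotent on $S$, the telescope conjecture holds at every height $n\geq1$.
\item If $p$ is not nilpotent on $S$, it fails at every height $n\geq2$.
\item If $S$ is a scheme over an algebraically closed field of characteristic different from $p$, it holds at every height $n\geq1$ after smashing with $\bS/(p,\tau)$.
\end{enumerate}
\end{thm}

Part (2) is deduced from \cite{BHLS}. We do not decide the case $n=1$ away from characteristic $p$.

The closest earlier results are algebraic. For the stable category of $BP_*BP$-comodules, Barthel and Heard \cite{BaHe} met the threshold $p>n+1$ and proved a convergence theorem. Finite homological dimension as a criterion for chromatic convergence is due to Barthel \cite{Bar}; see also Goerss \cite{Goe}. The use of the Chow degree to pass from motivic spectra to comodules comes from \cite{GWX,BKWX}. When $p$ is not invertible on $S$ we rely on the Hopkins--Morel isomorphism recently proved by Bachmann and Hopkins \cite{BH26}.

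\subsubsection*{Organization of the paper}
Section \ref{sec:reminder} fixes notation and states the results we quote. Section \ref{sec:smith} constructs $F$. Theorems \ref{thm:1}, \ref{thm:2} and \ref{thm:3} are proved in Sections \ref{sec:loc}, \ref{sec:conv} and \ref{sec:tel} respectively, and Section \ref{sec:ex} contains examples. The vanishing theorem for the moduli stack of formal groups is in Appendix \ref{sec:app}.

\section{A reminder on motivic spectra and cobordism}\label{sec:reminder}

We recall motivic spectra in \ref{sub:SH}, localizations in \ref{sub:loc} and cobordism in \ref{sub:MGL}. The theories we study are introduced in \ref{sub:landweber}. The prime $p$ and the integer $n\geq1$ are fixed, and all spectra are $p$-local.

\subsection{Motivic spectra}\label{sub:SH}
Every base $S$ is non-empty, Noetherian and of finite Krull dimension, and smooth schemes are of finite type. We regard $\SH(S)$ as a stable $\infty$-category, with unit $\bS$, mapping spectra $\map(-,-)$ and duality $D$. A \emph{suspension} is any $\Sigma^{a,b}$, where $\Sigma^{2,1}\bS=\bP^1$. The \emph{weight} of $(a,b)$ is $b$, and its \emph{Chow degree} is $a-2b$. For $U$ smooth over $S$ we put
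\[\pi^U_{a,b}X=[\Sigma^{a,b}\Sigma^\infty U_+,X],\]
and we drop $U$ when $U=S$. These functors are jointly conservative and commute with filtered colimits.

The \emph{cellular} spectra form the localizing subcategory $\SH(S)^{cell}$ generated by the spheres. A spectrum over $\bZ$ keeps its name after pullback to $S$. The following lemma reduces many statements to cellular spectra over $\bZ$.

\begin{lemma}\label{lem:Phi}
For $U$ smooth over $S$ there is a functor $\Phi_U:\SH(S)\to\SH(\bZ)^{cell}$ that preserves limits and colimits, with natural isomorphisms
\[\pi_{**}\Phi_UX\simeq\pi^U_{**}X,\qquad W\wedge\Phi_UX\simeq\Phi_U(W\wedge X)\quad\text{for }W\in\SH(\bZ)^{cell}.\]
\end{lemma}
\begin{proof}
Let $\Phi_U$ be the right adjoint of $W\mapsto W\wedge\Sigma^\infty U_+$. The left adjoint sends the spheres to compact objects, so $\Phi_U$ preserves colimits. The counit induces a map $W\wedge\Phi_UX\to\Phi_U(W\wedge X)$. It is invertible when $W$ is a sphere, hence when $W$ is cellular.
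\end{proof}

\subsection{Localizations and nilpotent completions}\label{sub:loc}
We use the notation of \cite{Man}. Thus $X_E$ is the Bousfield localization of $X$ at $E$. It commutes with smashing by dualizable spectra, and it is \emph{smashing} if $\bS_E\wedge X\to X_E$ is invertible for all $X$. Let $C(\eta)$ be the cone of $\eta$. Localization at $C(\eta)$ is $\eta$-completion, and every spectrum $C(\eta)\wedge X$ is $\eta$-complete; the proof of \cite[Proposition 3.1.6]{Man} works over any base.

For a homotopy ring spectrum $E$, let $\overline E$ be the fibre of the unit and $\overline E_s$ the cofibre of $\overline E^{\wedge(s+1)}\to\bS$. The nilpotent completion is $X^\wedge_E=\holim_s\overline E_s\wedge X$. It is $E$-local, and it equals $X$ if $X$ is an $E$-module. If $E$ is an $\mathbf E_\infty$-ring, then $X^\wedge_E\simeq\Tot(E^{\wedge(\bullet+1)}\wedge X)$ \cite[Proposition 2.14]{MNN}.

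A spectrum is \emph{connective} if it is bounded below in the homotopy $t$-structure. Compact spectra and $MGL$ are connective, and so are smash products of connective spectra.

\begin{thm}\label{thm:conn}
Let $X$ be connective.
\begin{enumerate}
\item For each smooth $U$ there is an integer $\alpha$ with $\pi^U_{a,b}X=0$ whenever $a-b<\alpha$ \cite[Section 3]{SS}.
\item There is an isomorphism $X^\wedge_{MGL}\simeq X^\wedge_\eta$ under $X$ \cite[Theorems 4.3.5 and 7.3.4]{Man}, \cite[Theorem 2.3]{BO}.
\end{enumerate}
\end{thm}

\subsection{Algebraic cobordism}\label{sub:MGL}
Let $\bL=\bZ_{(p)}[t_1,t_2,\dots]$ be the Lazard ring, with $t_i$ in weight $i$, and let $(\bL,\bL B)$ be the usual Hopf algebroid. Its graded comodules are the quasi-coherent sheaves on the stack $\cM$ of formal groups over $\bZ_{(p)}$. Put $v_0=p$ and $I_h=(v_0,\dots,v_{h-1})$. We write $\cM_{\leq n}$ for the open complement of the locus defined by $I_{n+1}$, and $\cM_h$ for the stratum of height exactly $h$. We set
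\[M^U(X)=\pi^U_{**}(MGL\wedge X),\qquad M^U_c(X)=\bigoplus_b\pi^U_{2b+c,b}(MGL\wedge X).\]
The $MGL$-modules $MGL\wedge MGL$ and $MGL\wedge\bP^d$ are free on classes of Chow degree zero, with the same structure formulas as in topology \cite[Section 6]{NSO}. In particular each $M^U_c(X)$ is a graded comodule.

\begin{thm}\label{thm:HM}
Over every base the following hold.
\begin{enumerate}
\item $MGL/(t_1,t_2,\dots)\simeq H\bZ$ \cite{Hoy}, \cite[Theorem 1.3]{BH26}.
\item $H\bZ$ is the zero slice of $\bS$ and is stable under pullback \cite[Section 1.2]{BEM}. Hence $\pi_{a,b}H\bZ=0$ for $b>0$.
\end{enumerate}
\end{thm}

\subsubsection{}\label{fields}
Over a field $k$, the Hopkins--Morel isomorphism gives a convergent spectral sequence from $\pi_{**}H\bZ\otimes\bL$ to $\pi_{**}MGL$ \cite[Section 8]{Hoy}. We use three standard consequences.
\begin{enumerate}
\item $M_c(\bS)=0$ for $c<0$, and $M_0(\bS)=\bL$.
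\item If $k=\bF_p$, then $M_c(\bS)=0$ for all $c\neq0$. Indeed the $p$-local motivic cohomology of $\bF_p$ is concentrated in bidegree $(0,0)$, by Quillen's computation of $K_*(\bF_p)$ and \cite{GL}.
\item If $k$ is algebraically closed of characteristic different from $p$, then $M(\bS/p)=\bL/p[\tau]$. Multiplication by $\tau$ is induced by a map $\Sigma^{0,-1}\bS/p\to\bS/p$ \cite{BEO}. Its cofibre satisfies $M(\bS/(p,\tau))=\bL/p$, in Chow degree zero.
\end{enumerate}

\subsection{Landweber exact theories}\label{sub:landweber}

\begin{defin}\label{def:landweber}
A \emph{Landweber ring of height $n$} is a cellular homotopy commutative ring spectrum $E$ over $\bZ$, with a ring map $MGL\to E$ and a map of graded $\bL$-algebras $A\to\pi_{2*,*}E$, such that:
\begin{enumerate}
\item $A$ is Landweber exact, $A/I_n\neq0$ and $A/I_{n+1}=0$;
\item $A\otimes_\bL M(X)\to\pi_{**}(E\wedge X)$ is an isomorphism for every cellular $X$.
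\end{enumerate}
\end{defin}

Examples are the $\mathbf E_\infty$-ring $v_n^{-1}MGL$ and, for $n=1$, the spectrum $KGL$ \cite{NSO}. By Lemma \ref{lem:Phi} we have $\pi^U_{**}(E\wedge X)\simeq A\otimes_\bL M^U(X)$ for all $S$, $U$ and $X$. Graded comodules over $(A,A\otimes_\bL\bL B\otimes_\bL A)$ are the quasi-coherent sheaves on $\cM_{\leq n}$ \cite{HS,Goe}. Thus $X$ is $E$-acyclic exactly when every $M^U(X)$ is $I_{n+1}$-power torsion, and $L_nX:=X_E$ depends only on $n$. Moreover $\pi^U_{**}(E^{\wedge(\bullet+1)}\wedge X)$ is a cobar complex, so the spectral sequence of the tower $\{\overline E_s\wedge X\}$ has
\begin{equation}\label{eq:E2}
E_2^s=H^s(\cM_{\leq n},M^U(X)).
\end{equation}
Here all weights are taken together.

\begin{rmk}
The description of the acyclic objects needs no ring structure, so it also applies to the motivic Johnson--Wilson $MGL$-modules $E(h)$ of \cite{NSO}. Put $K(h)=E(h)/I_h$. If $X$ is acyclic for $E(n-1)$ and $K(n)$, descending induction on $i<n$ shows that $v_i$ acts both invertibly and locally nilpotently on $\pi^U_{**}(E(n)/I_i\wedge X)$. Hence $E(n)\wedge X=0$. The converse is clear, so $L_n$ is also the localization at $K(0)\vee\dots\vee K(n)$.
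\end{rmk}

\section{Smith spectra}\label{sec:smith}

In this section we construct the spectrum $F$. We isolate the property we need in \ref{sub:pure}, and realize it in \ref{sub:F} with Smith's idempotent \cite[Appendix C]{Rav}.

\subsection{Pure spectra}\label{sub:pure}
For $h\geq1$ let $\cG_h$ be the automorphism group of the formal group of height $h$ over $\Fb$. It is the group of units in the maximal order of the division algebra of invariant $1/h$ over $\mathbb Q_p$. The fibre of a sheaf on $\cM$ at this formal group is a discrete representation of $\cG_h$.

\begin{defin}
A compact cellular spectrum $G$ over $\bZ$ is \emph{pure} if it is given a graded subcomodule $V(G)\subseteq M_0(G)$, free over $\bL$, a basis of which is a basis of the $MGL$-module $MGL\wedge G$. We call it \emph{$n$-free} if, for all $1\leq h\leq n$ and all subgroups $C\subseteq\cG_h$ of order $p$, the fibre of $V(G)$ at height $h$ is a free $\Fb[C]$-module.
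\end{defin}

For $G$ pure we have $M^U(G\wedge X)\simeq V(G)\otimes_\bL M^U(X)$ as comodules, and $E\wedge G$ is a finite sum of suspensions of $E$. So if $V(G)\neq0$, then $X$ is $E$-acyclic if and only if $G\wedge X$ is.

\begin{lemma}\label{lem:torsion}
The group $\cG_h$ has an element of order $p$ if and only if $p-1$ divides $h$. Such an element is a power series $x+ax^q+\cdots$ with $a\neq0$ and $q=p^{h/(p-1)}$. In particular $\bS$ is $n$-free if and only if $p>n+1$.
\end{lemma}
\begin{proof}
The field $\mathbb Q_p(\zeta_p)$ embeds in the division algebra exactly when its degree $p-1$ divides $h$. If $g$ has order $p$, then $(g-1)^{p-1}$ is $p$ times a unit. So the endomorphism $g-1$ has height $h/(p-1)$, which gives the formula.
\end{proof}

\subsection{The spectrum $F$}\label{sub:F}

\begin{const}\label{const:F}
Put $d=p^{\lfloor n/(p-1)\rfloor}$ and $m=(p-1)d(d-1)/2$. Let $\lambda$ be the partition of $m$ with parts $(p-1)(d-i)$ for $1\leq i<d$. The box in row $i$ and column $(p-1)j+u$, where $1\leq u\leq p-1$, has hook length $p(d-i-j)-u$. This is prime to $p$. Hence the Young symmetrizer of $\lambda$, divided by the product of the hook lengths, is an idempotent $e\in\bZ_{(p)}[\Sigma_m]$. We give $\bP^d$ a base point and set
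\[F=e\cdot(\Sigma^\infty\bP^d)^{\wedge m}.\]
If $p>n+1$, then $m=0$ and $F=\bS$. If $(p,n)=(2,1)$, then $F=\bP^2=\Sigma^{2,1}C(\eta)$.
\end{const}

\begin{prop}\label{prop:F}
The spectrum $F$ is pure and $n$-free, and $V(F)\neq0$.
\end{prop}
\begin{proof}
We may assume $d>1$. The spectrum $F$ is pure with $V(F)=e\cdot V(\bP^d)^{\otimes m}$. The fibre $N$ of $V(\bP^d)$ at height $h$ is dual to $(x)/(x^{d+1})\subset\Fb[x]/(x^{d+1})$. By Lemma \ref{lem:torsion}, an element of order $p$ in $\cG_h$ with $h\leq n$ acts on $N$ with order $p$. In a Jordan basis it belongs to $SL_d(\bF_p)$.

Since $e$ is defined over $\bZ_{(p)}$, the $SL_d$-module $e\cdot N^{\otimes m}$ has the same character as in characteristic zero, namely the Schur polynomial of $\lambda$. This is the character of the Steinberg module, which is simple and restricts to a projective module over $SL_d(\bF_p)$ \cite[Chapter 9]{Hum}. Thus $e\cdot N^{\otimes m}$ is the Steinberg module. It is non-zero, and free over each subgroup of order $p$.
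\end{proof}

\begin{lemma}\label{lem:eta}
Over a field that is not formally real, $F$ lies in the thick subcategory generated by the suspensions of $F\wedge C(\eta)$.
\end{lemma}
\begin{proof}
It suffices to show that $\eta^j\wedge F=0$ for some $j$, since then $F$ is a retract of $F\wedge C(\eta^j)$. For odd $p$ this holds because $\eta$ is killed by a power of $2$; see the proof of \cite[Lemma 3.2.1]{Man}. For $p=2$, the integer $d$ is even and $m\geq1$. The quotient $\bP^{2i}/\bP^{2i-2}$ is the Thom space of a bundle of degree $2i-1$ on $\bP^1$. Up to a unit its stable attaching map is $(2i-1)_\epsilon\,\eta=\eta$. So $F$ lies in the thick ideal generated by $C(\eta)$, and $\eta$ is nilpotent on each object of that ideal.
\end{proof}

\section{Localization at Landweber exact homology theories}\label{sec:loc}

We now prove Theorem \ref{thm:1}. A vanishing line, established in \ref{sub:van}, gives the positive statements in \ref{sub:smash}. The converse is in \ref{sub:converse}. Throughout, $E$ is a Landweber ring of height $n$ and $\nu=n^2+n$.

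\subsection{A vanishing line}\label{sub:van}

\begin{prop}\label{prop:van}
Let $G$ be pure and $n$-free.
\begin{enumerate}
\item The functor $X\mapsto(G\wedge X)^\wedge_E$ preserves colimits.
\item A composite of $\nu+1$ maps, each of which is zero on $M^U(-)$, is zero on $\pi^U_{**}(G\wedge-)^\wedge_E$.
\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{eq:E2} and Theorem \ref{thm:app}, the spectral sequence for $G\wedge X$ has $E_2^s=0$ for $s>\nu$. Let $B_s$ be the image of
\[\pi^U_{**}(\overline E_{s+1}\wedge G\wedge X)\longrightarrow\pi^U_{**}(\overline E_s\wedge G\wedge X),\]
so that $B_{-1}=0$. The first derived exact couple consists of exact sequences
\[E_2^s\longrightarrow B_s\longrightarrow B_{s-1}\longrightarrow E_2^{s+1}.\]
Hence $B_s\simeq B_{s-1}$ for $s>\nu$. The tower of homotopy groups is therefore pro-constant, and the Milnor sequence gives $\pi^U_{**}(G\wedge X)^\wedge_E\simeq B_\nu$. The right hand side commutes with sums in $X$. As the functor is exact, this proves (1).

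The kernels of the maps $B_\nu\to B_s$ give a natural filtration whose $\nu+1$ graded pieces are subquotients of $E_2^0,\dots,E_2^\nu$. A map that is zero on $M^U$ is zero on these pieces, which proves (2).
\end{proof}

\subsection{Comparison of localization and nilpotent completion}\label{sub:smash}
Let $\Lambda$ be the limit of the tower $\{\overline E_s\}$ in $\SH(\bZ)^{cell}$. There are natural maps
\[X\longrightarrow\Lambda\wedge X\xrightarrow{\ \gamma_X\ }X^\wedge_E.\]

\begin{thm}\label{thm:smash}
Let $X\in\SH(S)$.
\begin{enumerate}
\item The natural map $L_nX\to X^\wedge_E$ is an isomorphism.
\item If $G$ is pure and $n$-free, then $G\wedge\Lambda\wedge X\simeq G\wedge L_n\bS\wedge X\simeq G\wedge L_nX$.
\item $L_nX\simeq(L_n\bS\wedge X)_F$. In particular $L_n$ is smashing if $p>n+1$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $G$ be pure and $n$-free. We first show that $\gamma_{G\wedge X}$ is invertible. Put $X'=\Phi_UX$. Since $\Lambda$, $G$ and the $\overline E_s$ are cellular, Lemma \ref{lem:Phi} identifies $\Phi_U(\gamma_{G\wedge X})$ with
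\[\Lambda\wedge G\wedge X'\longrightarrow\holim_s\overline E_s\wedge G\wedge X',\]
the limit being formed in $\SH(\bZ)^{cell}$. Consider this map for an arbitrary cellular $X'$. It is invertible when $X'$ is a sphere, because $G$ is dualizable. Both sides preserve colimits in $X'$, by Proposition \ref{prop:van} over $\bZ$. So it is always invertible, and so is $\gamma_{G\wedge X}$.

Take $G=F$ and $X=E$. Since $F\wedge E$ is its own completion, $F\wedge E\to\Lambda\wedge F\wedge E$ is invertible. Thus $\bS\to\Lambda$ is an $E$-equivalence. It follows for every $X$ that
\[F\wedge X\longrightarrow F\wedge\Lambda\wedge X\simeq F\wedge X^\wedge_E\]
is an $E$-equivalence, and hence so is $X\to X^\wedge_E$. The target is $E$-local, which proves (1).

We now have $G\wedge\Lambda\wedge X\simeq G\wedge L_nX$. Its special case $G\wedge\Lambda\simeq G\wedge L_n\bS$ gives the rest of (2). By (2) the map $L_n\bS\wedge X\to L_nX$ is an $F$-equivalence. Its target is $F$-local, because $F$-acyclic spectra are $E$-acyclic. This proves (3).
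\end{proof}

\subsection{Failure of the smash product theorem}\label{sub:converse}

\begin{thm}\label{thm:converse}
Let $G$ be pure. The functor $G\wedge L_n(-)$ on $\SH(S)$ preserves sums if and only if $G$ is $n$-free. In particular $L_n$ is not smashing if $p\leq n+1$.
\end{thm}
\begin{proof}
One implication is Theorem \ref{thm:smash}. Assume that the functor preserves sums, and take $E=v_n^{-1}MGL$. Consider the cofibre sequence of the evaluation map,
\[K\longrightarrow DF\wedge F\longrightarrow\bS\xrightarrow{\ \partial\ }\Sigma K.\]
By the triangle identity $F\wedge\partial=0$, so $E\wedge\partial=0$. The colimit of $\bS\to\Sigma K\to\Sigma^2K^{\wedge2}\to\cdots$ is therefore $E$-acyclic. By the assumption and the compactness of $G$, the class
\[\xi_r\in\pi_{-r,0}\,L_n(DG\wedge G\wedge K^{\wedge r})\]
represented by $\mathrm{id}_G\wedge\partial^r$ vanishes for some $r\geq1$. For a point $x:\Spec k\to S$, the functor $x^*$ preserves $E$-equivalences. So $\xi_r$ also vanishes over $k$, and we may assume $S=\Spec k$.

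Let $W$ be a spectrum such that $MGL\wedge W$ is a finite sum of modules $\Sigma^{2b,b}MGL$. By \ref{fields}, the terms of $\map(\bS,E^{\wedge(\bullet+1)}\wedge W)$ have no negative homotopy groups. Their $\pi_0$ is the weight zero cobar complex of $M_0(W)$. Truncating and totalizing gives, by Theorem \ref{thm:smash}, a natural map
\[\map(\bS,L_nW)\longrightarrow R\Gamma(\cM_{\leq n},M_0(W)).\]
A cofibre sequence of such spectra that is short exact on $M_0$ stays a cofibre sequence after truncation. So this map commutes with the corresponding connecting homomorphisms.

This applies to the sequence defining $K$ and to its smash products with $DG\wedge G\wedge K^{\wedge i}$, since the trace $\End V(F)\to\bL$ is surjective. Write $Q$ for the kernel of the trace. Then $\xi_r$ maps to the image of $\mathrm{id}\in H^0(\End V(G))$ under the connecting homomorphisms of the sequences
\[0\longrightarrow Q^{\otimes(i+1)}\longrightarrow\End V(F)\otimes Q^{\otimes i}\longrightarrow Q^{\otimes i}\longrightarrow0\qquad(0\leq i<r)\]
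tensored with $\End V(G)$. Restrict to a subgroup $C\subseteq\cG_h$ of order $p$, with $h\leq n$. The middle terms become free, so the connecting homomorphisms are isomorphisms on Tate cohomology. As $\xi_r=0$, the identity of the fibre of $V(G)$ is zero in $\hat H^0(C,-)$. By Higman's criterion this fibre is projective, hence free, over $\Fb[C]$.

The last assertion is the case $G=\bS$, together with Lemma \ref{lem:torsion}.
\end{proof}

\section{The chromatic tower}\label{sec:conv}

In this section we prove Theorem \ref{thm:2}. We bound the flat dimension of cobordism modules in \ref{sub:flat}, and deduce convergence in \ref{sub:conv}.

\subsection{Spectra of bounded weight}\label{sub:flat}

\begin{defin}
A spectrum $X$ has \emph{bounded weight} if for each smooth $U$ there is an integer $\beta$ such that $\pi^U_{a,b}(H\bZ\wedge X)=0$ for all $a$ and all $b>\beta$.
\end{defin}

\begin{lemma}\label{lem:bounded}
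Compact spectra have bounded weight.
\end{lemma}
\begin{proof}
The condition defines a thick subcategory stable under suspensions. So we may take $X=\Sigma^\infty Y_+$, with $f:Y\to S$ smooth and separated of relative dimension $d$. After a base change we may take $U=S$. Since $H\bZ$ is oriented, the six functor formalism \cite{CD} gives
\[H\bZ\wedge X=f_\sharp H\bZ\simeq\Sigma^{2d,d}f_!H\bZ.\]
Choose a compactification $\bar f:\overline Y\to S$ with boundary $g:Z\to S$. Then $f_!H\bZ$ is the fibre of $\bar f_*H\bZ\to g_*H\bZ$. Theorem \ref{thm:HM}(2), applied over $\overline Y$ and $Z$, shows that $\beta=d$ works.
\end{proof}

\begin{prop}\label{prop:flat}
If $X$ is connective and of bounded weight, then each $\bL$-module $M^U_c(X)$ has finite flat dimension.
\end{prop}
\begin{proof}
The family $\{\Sigma^{2b,b}MGL\}_{b\in\bZ}$ is a graded $\mathbf E_\infty$-ring \cite[Section 16]{BH21}. So the ordinary spectra
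\[R(b)=\map(\Sigma^{2b,b}\bS,MGL),\qquad N(b)=\map(\Sigma^{2b,b}\Sigma^\infty U_+,MGL\wedge X)\]
form a graded $\mathbf E_\infty$-ring $R$ and a graded $R$-module $N$, with $\pi_cN=M^U_c(X)$.

Let $\mathbf S$ be the $p$-local topological sphere. Each $t_i\in\pi_0R(i)$ defines a map to $R$ from the free associative algebra $\mathbf S[t_i]$. Since $R$ is commutative, these combine to a map of graded associative algebras
\[P=\bigotimes_{i\geq1}\mathbf S[t_i]\longrightarrow R.\]
The ring $P$ is free over $P_r=\bigotimes_{i\leq r}\mathbf S[t_i]$ on the monomials in the remaining variables. The graded spectrum $\mathbf S\otimes_PN$ is the iterated cofibre $N/(t_1,t_2,\dots)$. By Theorem \ref{thm:HM}(1) and the hypothesis, it vanishes in weights greater than some $\beta$. By Theorem \ref{thm:conn}(1) there is an $\alpha$ with $\pi_jN(b)=0$ for $j<\alpha-b$.

Fix $c$ and put $b_0=\alpha-c-1$. Enlarge $\beta$ so that $r=\beta-b_0\geq0$. We construct $P_r$-modules $N_b\to N$ for $b_0-1\leq b\leq\beta$, starting from $N_{b_0-1}=0$. Given $N_{b-1}$, place the fibre of $N_{b-1}(b)\to N(b)$ in weight $b$. The free $P_r$-module on this fibre maps to $N_{b-1}$, and we let $N_b$ be the cofibre. Then $N_b$ vanishes in weights below $b_0$, and $N_b\to N$ is invertible in weights $b_0,\dots,b$.

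Put $N'=P\otimes_{P_r}N_\beta$. It agrees with $N_\beta$ in weights at most $\beta$, because the new variables have weight greater than $r$. Also $\mathbf S\otimes_PN'$ lives in weights $b_0,\dots,\beta$. Let $C$ be the cofibre of $N'\to N$. We claim that
\[\pi_jC(b)=0\quad\text{for all $b$ and all }j\leq c+1.\]
For $b<b_0$ we have $C(b)=N(b)$ and $\alpha-b\geq c+2$. For $b_0\leq b\leq\beta$ we have $C(b)=0$. For $b>\beta$ we use induction on $b$. The bar construction filters the cofibre of $C(b)\to(\mathbf S\otimes_PC)(b)$ by sums of spectra $\Sigma^iC(b')$ with $i\geq1$ and $b'<b$. So this cofibre has no homotopy in degrees at most $c+2$. Since $(\mathbf S\otimes_PC)(b)=0$, the claim follows.

Consequently
\[M^U_c(X)\simeq\pi_cN'\simeq\bL\otimes_{\bZ_{(p)}[t_1,\dots,t_r]}\pi_cN_\beta,\]
and this module has flat dimension at most $r+1$.
\end{proof}

\subsection{Convergence}\label{sub:conv}
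Call $Y$ \emph{chromatically complete} if $Y\to\holim_nL_nY$ is invertible. Such spectra form a thick subcategory.

\begin{lemma}\label{lem:MGLcomplete}
If every $M^U_c(Y)$ has finite flat dimension, then $MGL\wedge Y$ is chromatically complete.
\end{lemma}
\begin{proof}
Let $\Gamma_n$ be the total fibre of the cube $T\mapsto MGL[v_i^{-1}:i\in T]\wedge Y$, where $T\subseteq\{0,\dots,n\}$. The cofibre of $\Gamma_n\to MGL\wedge Y$ is a finite limit of modules over the rings $v_i^{-1}MGL$ with $i\leq n$, so it is $L_n$-local. Each such $v_i$ acts locally nilpotently on $M^U(\Gamma_n)$ through the module structure of $\Gamma_n$. The ideal $I_{n+1}$ is invariant, so $M^U(\Gamma_n)$ is $I_{n+1}$-power torsion as a comodule. Hence $\Gamma_n$ is the fibre of $MGL\wedge Y\to L_n(MGL\wedge Y)$.

Filter $\Gamma_n$ by the cardinality $j$ of $T$. In the resulting finite spectral sequence, the $E_2$-terms that contribute to $\pi^U_{**}\Gamma_n$ in Chow degree $c$ are
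\[H^j_{I_{n+1}}\big(M^U_{c+j}(Y)\big)\simeq\mathrm{Tor}^\bL_{n+1-j}\big(\bL/(v_0^\infty,\dots,v_n^\infty),M^U_{c+j}(Y)\big).\]
The isomorphism holds because $v_0,\dots,v_n$ is a regular sequence. Fix $c$ and $l$. For $n$ large these groups vanish for all $j\leq l+1$, so every class of Chow degree $c$ has filtration at least $l+2$. The map $\Gamma_n\to\Gamma_l$ preserves the filtration, and filtration $l+2$ of $\Gamma_l$ is zero. Thus each tower $\{\pi^U_{a,b}\Gamma_n\}_n$ is pro-zero, and $\holim_n\Gamma_n=0$.
\end{proof}

\begin{thm}\label{thm:convergence}
Let $X$ be connective and of bounded weight, for instance compact. Then $\holim_nL_nX\simeq X^\wedge_\eta$ under $X$.
\end{thm}
\begin{proof}
Put $X^s=\overline{MGL}^{\wedge s}\wedge X$ and $X_s=\overline{MGL}_s\wedge X$. The maps $X^{s+1}\to X^s$ are zero on every $M^U$. By Proposition \ref{prop:van}(2) and Theorem \ref{thm:smash}, we get $F\wedge\holim_sL_nX^s=0$. So $\holim_sL_nX^s$ is both local and acyclic, and it vanishes. Therefore $L_nX\simeq\holim_sL_nX_s$.

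The spectrum $X_s$ is a finite extension of the spectra $MGL\wedge X^i$ with $i\leq s$. Each $M^U_c(X^i)$ is a sum of weight shifts of $M^U_{c+i}(X)$. By Proposition \ref{prop:flat} and Lemma \ref{lem:MGLcomplete}, $X_s$ is chromatically complete. Exchanging the limits gives
\[\holim_nL_nX\simeq\holim_s\holim_nL_nX_s\simeq\holim_sX_s=X^\wedge_{MGL}.\]
We conclude by Theorem \ref{thm:conn}(2).
\end{proof}

\section{Telescopes}\label{sec:tel}

In \ref{sub:moore} we construct periodic self-maps in the cases where cobordism is concentrated in Chow degree zero. They give the positive parts of Theorem \ref{thm:3} in \ref{sub:teltrue}. The negative part is proved in \ref{sub:telfalse}. We take $E=v_n^{-1}MGL$.

\subsection{Generalized Moore spectra}\label{sub:moore}
In this subsection the base is a field $k$ of one of two kinds. Either $k=\bF_p$, and we put $\Theta=\bS$ and $h_0=0$. Or $k$ is algebraically closed of characteristic different from $p$, and we put $\Theta=\bS/(p,\tau)$ and $h_0=1$. Call a cellular spectrum $Y$ over $k$ \emph{discrete} if $M(Y)=M_0(Y)$. By \ref{fields}, $\Theta$ is discrete. The next lemma is a form of the comparison with comodules in \cite{GWX,BKWX}.

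\begin{lemma}\label{lem:discrete}
Let $Y$ and $Y'$ be discrete.
\begin{enumerate}
\item The groups $\pi_{2b-s,b}Y^\wedge_{MGL}$ and $\pi_{2b-s,b}L_nY$ are naturally the weight $b$ parts of $H^s(\cM,M(Y))$ and $H^s(\cM_{\leq n},M(Y))$.
\item If $Y'\simeq(Y')^\wedge_{MGL}$, then every map of comodules $M(Y)\to M(Y')$ is induced by a map $Y\to Y'$.
\end{enumerate}
\end{lemma}
\begin{proof}
The terms of $\map(\Sigma^{2b,b}\bS,MGL^{\wedge(\bullet+1)}\wedge Y)$ have homotopy only in degree zero, where they form the cobar complex. The same holds with $E$ in place of $MGL$. With Theorem \ref{thm:smash} this gives (1).

By \ref{fields}(1), the compact objects $\Sigma^{2b,b}MGL$ generate a $t$-structure on cellular $MGL$-modules. Its heart consists of the modules with homotopy in Chow degree zero, and is equivalent to graded $\bL$-modules. Hence $\map(Y,MGL^{\wedge(s+1)}\wedge Y')$ has no positive homotopy groups, and its $\pi_0$ is $\Hom_\bL(M(Y),\bL B^{\otimes s}\otimes M(Y'))$. So $\pi_0$ of the totalization is the equalizer of the first two cofaces. This is the group of comodule maps, which proves (2).
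\end{proof}

\begin{const}
We define compact, discrete, $\eta$-complete spectra $Y_h$ for $h\geq h_0$, starting with $Y_{h_0}=C(\eta)\wedge\Theta$. They satisfy
\[M(Y_h)\simeq V(C(\eta))\otimes_\bL\bL/J_h,\]
where $J_0=0$ and $J_h=(p,v_1^{i_1},\dots,v_{h-1}^{i_{h-1}})$ is an invariant ideal for $h\geq1$.

Suppose $Y_h$ is given. Some power $v_h^{i_h}$ is primitive modulo $J_h$: take $i_0=1$, and a large power of $p$ if $h\geq1$. By Theorem \ref{thm:conn}(2) and Lemma \ref{lem:discrete}, multiplication by $v_h^{i_h}$ is induced by a self-map of $Y_h$ of Chow degree zero. Let $Y_{h+1}$ be its cofibre and $T_h$ its mapping telescope. Since $v_h$ is not a zero divisor on $\bL/J_h$, the spectrum $Y_{h+1}$ has the required properties.
\end{const}

\begin{prop}\label{prop:tellocal}
For $h_0\leq h\leq n$, the map $F\wedge T_h\to F\wedge\Lambda\wedge T_h$ is an isomorphism.
\end{prop}
\begin{proof}
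Put $T=F\wedge T_h$. Both sides are cellular, and the target is $L_nT$ by Theorem \ref{thm:smash}. So it suffices to compare $\pi_{**}$. The spectrum $F\wedge Y_h$ is discrete and $MGL$-nilpotent complete, and cobar complexes commute with filtered colimits. By Lemma \ref{lem:discrete}(1), the map on homotopy groups is therefore the restriction
\[H^*(\cM,M(T))\longrightarrow H^*(\cM_{\leq n},M(T)).\]
The comodule $M(T)$ is killed by a power of $I_h$, and $v_h$ acts invertibly on it. So it has a finite filtration by sheaves pushed forward from $\cM_h$. The maps from $\cM_h$ to $\cM$ and to $\cM_{\leq n}$ are affine. Hence the restriction is an isomorphism for each of these sheaves, and thus for $M(T)$.
\end{proof}

\subsection{The telescope conjecture in characteristic $p$ and modulo $\tau$}\label{sub:teltrue}

\begin{thm}\label{thm:teltrue}
Let $k$ and $\Theta$ be as in \ref{sub:moore}, let $S$ be a $k$-scheme, and let $X\in\SH(S)$ be $E$-acyclic. Then $F\wedge\Theta\wedge X$ lies in the localizing ideal generated by $Y_{n+1}$, and hence in $\cA_n(S)$. In particular the telescope conjecture holds over every base on which $p$ is nilpotent.
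\end{thm}
\begin{proof}
Let $\mathcal I$ be this ideal. It is generated by the suspensions of the spectra $Y_{n+1}\wedge\Sigma^\infty U_+$. These are compact and $E$-acyclic, so $\mathcal I\subseteq\cA_n(S)$.

Pull back Proposition \ref{prop:tellocal} to $S$. Since $\Lambda$ is defined over $\bZ$, Theorem \ref{thm:smash} gives
\[F\wedge T_h\wedge X\simeq F\wedge\Lambda\wedge T_h\wedge X\simeq F\wedge L_n(T_h\wedge X)=0\qquad(h_0\leq h\leq n).\]
The fibre of $Y_h\to T_h$ is a colimit of finite extensions of suspensions of $Y_{h+1}$. By descending induction, $F\wedge Y_h\wedge X\in\mathcal I$ for $h_0\leq h\leq n+1$. For $h=h_0$ this says that $F\wedge C(\eta)\wedge\Theta\wedge X\in\mathcal I$, and Lemma \ref{lem:eta} removes the factor $C(\eta)$.

If $p$ is nilpotent on $S$, then $S_{red}$ is an $\bF_p$-scheme and $\SH(S)\simeq\SH(S_{red})$.
\end{proof}

\subsection{Failure away from characteristic $p$}\label{sub:telfalse}
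Let $k$ be algebraically closed of characteristic different from $p$. Compact objects of $\SH(k)$ are dualizable \cite[Appendix B]{LYZ}. \'Etale realization is a symmetric monoidal, colimit preserving functor from $\SH(k)$ to $p$-complete spectra \cite{Bac}. It sends $MGL$ to $MU^\wedge_p$, compatibly with orientations \cite{Qui,BBX}.

\begin{thm}\label{thm:telfalse}
If $n\geq2$ and $p$ is not nilpotent on $S$, there is an $E$-acyclic $X\in\SH(S)$ with $F\wedge X\notin\cA_n(S)$.
\end{thm}
\begin{proof}
Choose a geometric point of $S$ of characteristic different from $p$. Let $\rho$ be pullback to this point followed by \'etale realization, and let $\rho_*$ be its right adjoint.

Let $T(n)$ be the telescope of a topological finite spectrum of type $n$, and let $W$ be the fibre of $T(n)\to L_nT(n)$. Then $MU\wedge W=0$, and $Z\wedge W=0$ for every finite $Z$ of type greater than $n$ \cite[Section 7.5]{Rav}. By \cite{BHLS} we have $W\neq0$. As $W$ is $p$-power torsion, also $W/p\neq0$. Put $X=\rho_*(W/p)$.

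For $Y$ compact over $S$ and $C$ cellular over $\bZ$, the projection map gives an isomorphism
\[\map(Y,C\wedge X)\simeq D(\rho Y)\wedge\rho C\wedge W/p.\]
Indeed it is an isomorphism when $C$ is a sphere. Both sides preserve colimits in $C$, because $p$-completion has no effect after smashing with $W/p$.

Taking $C=E$ shows that $X$ is $E$-acyclic, since $\rho E$ is an $MU$-module. The spectrum $\rho F/p$ is finite, and its $MU$-homology is a non-zero free $\bL/p$-module. By the thick subcategory theorem it generates the same thick subcategory as $\mathbf S/p$. Hence $\rho F\wedge W/p\neq0$, and $F\wedge X\neq0$.

Let $Y$ be compact and $E$-acyclic. Then $\rho Y/p$ is finite and $v_n^{-1}MU$-acyclic, so it has type greater than $n$. The same holds for $D(\rho Y)/p$, and therefore $\map(Y,F\wedge X)=0$. So $F\wedge X$ is a non-zero object right orthogonal to $\cA_n(S)$, and it does not belong to $\cA_n(S)$.
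\end{proof}

\section{Examples and applications}\label{sec:ex}

We record some special cases of the results of Sections \ref{sec:loc} and \ref{sec:conv}.

\subsection{Algebraic K-theory}
We have $X_{KGL}\simeq X^\wedge_{KGL}$ for every $p$-local $X$. At odd primes $KGL$-localization is smashing. At $p=2$ it is not, and Theorem \ref{thm:smash} reads
\[X_{KGL}\simeq(\bS_{KGL}\wedge X)^\wedge_\eta.\]
An $\eta$-completion also appears in the description of $KGL/2$-localization in \cite{BOQ}. Theorem \ref{thm:converse} shows that it cannot be omitted from our formula.

\subsection{The Adams--Novikov spectral sequence}
For every $X$ and $U$, the spectral sequence \eqref{eq:E2} converges conditionally to $\pi^U_{**}L_nX$. If $p>n+1$, or if $X$ is replaced by $F\wedge X$, its $E_2$-page vanishes above the line $s=n^2+n$ and the convergence is strong.

\subsection{Smooth varieties}
Let $p$ be odd and let $k$ be a field that is not formally real, so that $\eta=0$. Then $\Sigma^\infty Y_+\simeq\holim_nL_n\Sigma^\infty Y_+$ for every smooth $k$-variety $Y$. The characteristic of $k$ may be equal to $p$.

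\subsection{Eilenberg--MacLane spectra}
The constant motivic spectrum on a bounded below topological spectrum is connective and has bounded weight, with $\beta=0$. So Theorem \ref{thm:convergence} applies to the constant spectrum on the topological $H\bF_p$, although all topological chromatic localizations of $H\bF_p$ vanish. On the other hand, the motivic spectrum $H\bZ/p$ is connective, $\eta$-complete and non-zero, while $L_n(H\bZ/p)=0$ for all $n$. The hypothesis of bounded weight therefore cannot be dropped.

\appendix
\section{Cohomology of the moduli of formal groups}\label{sec:app}

This appendix is purely algebraic. It gives a version, for arbitrary quasi-coherent sheaves, of the vanishing argument of Hopkins and Ravenel \cite[Section 8.3]{Rav}.

\subsection{Analytic groups}

\begin{lemma}\label{lem:group}
Let $\cG$ be a compact $p$-adic analytic group of dimension $\delta$. Let $V$ be a finite dimensional discrete $\Fb$-representation that is free over every elementary abelian $p$-subgroup. Then $H^s(\cG,V\otimes N)=0$ for all $s>\delta$ and all discrete representations $N$.
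\end{lemma}
\begin{proof}
Choose a torsion-free open normal pro-$p$ subgroup $H_0$ acting trivially on $V$. Its open subgroups have cohomological dimension $\delta$, by Lazard and Serre \cite{Ser}.

For an open normal subgroup $H\subseteq H_0$, consider the finite set of elementary abelian $p$-subgroups of $\cG/H$. These sets form an inverse system. Its limit is the set of closed elementary abelian $p$-subgroups of $\cG$, and each of these injects into $\cG/H_0$. By finiteness we can choose $H$ so that every elementary abelian $p$-subgroup $K/H\subseteq\cG/H$ has the same image in $\cG/H_0$ as some elementary abelian $p$-subgroup of $\cG$.

For such a $K$, the module $V$ is free over $K/(K\cap H_0)$. So $V\otimes N'$ is coinduced from $K\cap H_0$ for each discrete $K$-module $N'$, and $H^s(K,V\otimes N')=0$ for $s>\delta$. By Carlson's theorem \cite{Car}, the trivial $\Fb[\cG/H]$-module is a summand of a module with a finite filtration whose quotients are induced from elementary abelian $p$-subgroups. Tensoring with $V\otimes N$ and applying Shapiro's lemma proves the claim.
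\end{proof}

\subsection{The vanishing theorem}

\begin{thm}\label{thm:app}
Let $V$ be a vector bundle on $\cM$ whose fibre at height $h$ is free over every subgroup of order $p$ of $\cG_h$, for $1\leq h\leq n$. Then $H^s(\cM_{\leq n},V\otimes N)=0$ for all $s>n^2+n$ and all quasi-coherent $N$.
\end{thm}
\begin{proof}
The stack $\cM_0$ is $B\mathbb G_m$ over $\mathbb Q$, which has no higher cohomology. Let $1\leq h\leq n$. After extension of scalars to $\Fb$, quasi-coherent cohomology on $\cM_h$ is continuous cohomology of $\cG_h$ with discrete coefficients \cite{Goe}. This group has dimension $h^2$. Its finite abelian subgroups are cyclic, since they lie in a division algebra. So Lemma \ref{lem:group} gives $H^s(\cM_h,V\otimes-)=0$ for $s>h^2$. By extensions and filtered colimits, $H^s(\cM_{\leq h},V\otimes N')=0$ for $s>h^2$ whenever $N'$ is $I_h$-power torsion.

The local cohomology sheaves of $N$ along $\cM_h\subseteq\cM_{\leq h}$ are $I_h$-power torsion. They vanish above degree $h$, because $I_h$ has $h$ generators. Hence the fibre of
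\[R\Gamma(\cM_{\leq h},V\otimes N)\longrightarrow R\Gamma(\cM_{\leq h-1},V\otimes N)\]
has no cohomology above degree $h^2+h$. The theorem follows by induction on $h$.
\end{proof}

\end{document}
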